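\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\Sph}{\mathsf S}
\newcommand{\II}{\mathrm{II}}
\title{Widths and closed minimal surfaces in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
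\begin{abstract}
Min-max theory for parametrized surfaces produces branched minimal surfaces from
sweepouts by maps of one fixed surface. For general manifolds such sweepouts have
been available only up to dimension five. This paper removes the restriction on
the dimension. First, we show that every closed Riemannian manifold of dimension
at least three contains a closed branched minimal surface, of genus bounded
independently of the metric. Second, we attach a positive width to every
homologically nontrivial cycle of dimension at least two. It is the total area of
finitely many branched minimal surfaces, unless there is a minimal sphere of no
larger area. Third, we bound the least area of a minimal sphere by Perelman's
width. Our sweepouts consist of the fibers of a generic piecewise linear map.
Their topology varies, and we tighten them over one simplex of the parameter
space at a time.
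\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$. A
\emph{branched minimal surface} in $M$ is a nonconstant weakly conformal harmonic
map from a closed connected Riemann surface to $M$. Outside finitely many branch
points it is a minimal immersion \cite{GOR}. Its genus is that of the domain, and
its area is counted with multiplicity. If the genus is zero we call it a
\emph{minimal sphere}. Let $\Sph(M)$ be the least area of a minimal sphere, with
$\Sph(M)=\infty$ if there is none.

By the theorem of Lyusternik and Fet \cite{LF}, $M$ contains a closed geodesic.
The corresponding statement for surfaces is known in several cases. Sacks and
Uhlenbeck \cite{SU81} found a minimal sphere whenever $M$ is not aspherical.
Schoen and Yau \cite{SY} and Sacks and Uhlenbeck \cite{SU82} found branched
minimal surfaces from incompressible maps of surfaces. If $H_2(M;\Z)\ne0$, one
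can minimize the area of an integral cycle \cite{Chang,DSS}. For $n=3$, Pitts
\cite{Pitts} obtained an embedded minimal surface. In general, the min-max theory
of Almgren \cite{Almgren65} gives a stationary integral varifold of dimension
two, whose regularity in higher codimension is not known.

One way around this difficulty is to use widths whose competitors are maps.
Perelman \cite{Perelman} defined a width by families of loops and the disks that
fill them. Colding and Minicozzi \cite{CM08} used families of two-spheres, and
showed that their width is a sum of areas of minimal spheres. Qin \cite{Qin}
recently compared these two widths and proved a sharp lower bound for Perelman's
width under an upper curvature bound. Zhou \cite{Zhou10,Zhou17} developed the
theory for tori and for surfaces of higher genus. Rivi\`ere \cite{Riviere} and
Pigati and Rivi\`ere \cite{PR} gave a different approach for immersions of a
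fixed surface.

To apply these theories one needs a nontrivial family of maps from one surface.
For $n=3$ it comes from a Heegaard splitting. Cheng and Zhou \cite{ChengZhou}
built such families from multisections, and so proved that $M$ contains a
branched minimal surface if $n=4$ or $n=5$. To our knowledge the question has
remained open for aspherical manifolds of dimension $n\ge6$.

Our first result answers it in every dimension.

\begin{theoremA}
Every closed Riemannian manifold $M$ of dimension $n\ge3$ contains a branched
minimal surface. If $M$ has a smooth triangulation with $N$ simplices of
dimension $n$, then for every metric there is such a surface of genus at most
$(n+1)N/2$.
\end{theoremA}

Theorem~A follows from a min-max theorem, which we now state. A
\emph{pseudomanifold} of dimension $d\ge2$ is a finite simplicial complex $X$
that is a union of oriented $d$-simplices, such that every $(d-1)$-simplex is a
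face of exactly two of them and receives opposite orientations from the two.
Every class in $H_d(M;\Z)$ is the image of the fundamental class $[X]$ of a
pseudomanifold. A map $f\colon X\to\R^{d-2}$ is \emph{generic} if it is affine on
each simplex and any $d-1$ distinct vertices have affinely independent images.
Its fibers are oriented surfaces with finitely many singular points. Let
$\gamma(f)$ be the largest genus of a fiber (Lemma~\ref{lem:fibers}). For a
continuous map $\phi_0\colon X\to M$ we define the \emph{width}
\[
 W(\phi_0,f)=\inf_{\phi}\ \sup_{y\in\R^{d-2}}\Area\bigl(\phi|_{f^{-1}(y)}\bigr).
\]
Here $\phi$ ranges over the maps homotopic to $\phi_0$ that are piecewise smooth
along the fibers, in the sense of Section~\ref{sec:sweepouts}. Maps that are
smooth on each simplex of $X$ are allowed.

Our second result identifies this number.

\begin{theoremB}
Let $X$ be a pseudomanifold of dimension $d\ge2$ and $f\colon X\to\R^{d-2}$ a
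generic map. Let $\phi_0\colon X\to M$ be continuous with $\phi_{0*}[X]\ne0$ in
$H_d(M;\Z)$, and $W=W(\phi_0,f)$. Then $0<W<\infty$, and at least one of the
following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a minimal sphere in $M$ of area at most $W$.
\item There are finitely many branched minimal surfaces in $M$ whose areas add
up to $W$ and whose genera add up to at most $\gamma(f)$.
\end{enumerate}
\end{theoremB}

\begin{remark}
In both cases there is a branched minimal surface of genus at most $\gamma(f)$
and area at most $W$. If $M$ has nonpositive sectional curvature, it contains no
minimal sphere, so (b) holds. In case (a) we do not prove that $W$ is a sum of
areas. Nor do we exclude branch points, self-intersections or multiple covers.
\end{remark}

Our third result concerns Perelman's width. Let $\Lambda M$ be the space of
contractible $C^1$ loops, and identify $M$ with the constant loops. The filling
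area $A(c)$ of $c\in\Lambda M$ is the infimum of the areas of Lipschitz disks
with boundary $c$. Let $\alpha\in\pi_k(\Lambda M,M)$, $k\ge1$, be a free homotopy
class of maps $\Gamma\colon(B^k,\partial B^k)\to(\Lambda M,M)$. It is
\emph{nontrivial} if it contains no map into $M$. Its width is
\[
 A(\alpha)=\inf_{\Gamma\in\alpha}\ \sup_{x\in B^k}A(\Gamma(x)).
\]
The estimates for $A(\alpha)$ in \cite{Perelman,Qin} do not pass through closed
minimal surfaces. The next theorem shows that $A(\alpha)$ nevertheless controls
one, with no assumption on the curvature.

\begin{theoremC}
If $\alpha\in\pi_k(\Lambda M,M)$ is nontrivial, then $M$ contains a minimal
sphere of area at most $2k\,A(\alpha)$.
\end{theoremC}

For $k=1$ equality holds on the round two-sphere. We do not know the best
constant for $k\ge2$.

To prove Theorem~B we do not look for a family of maps from one surface. We
triangulate the image of $f$ so that the fibers over the interior of each simplex
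are copies of one singular surface. The fibers over a face are obtained from it by
collapsing cells. Pulling a map back by such a collapse does not increase its
area (Lemma~\ref{lem:pullback}). If (a) and (b) both fail, the harmonic map heat
flow pushes any compact family of maps from a fixed smooth surface below the
level $W$ (Proposition~\ref{prop:gap}). The same holds for a singular fiber. The
flow moves apart the sheets that meet at a singular point, but we can reconnect
them by arcs, which have no area (Lemma~\ref{lem:compress}). We then lower the
areas over the vertices, over the edges, and so on. Each step involves only one
surface, so no estimate across a change of topology is needed. In the end all
fibers have area less than $W$, which is a contradiction.

The analysis on a fixed surface is a variant of the min-max theorems in
\cite{CM08,Zhou17,ChengZhou}. We use the heat flow \cite{Struwe} in place of
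harmonic replacement, and treat long cylinders as in \cite{Zhu,RTZ}. The
positivity of the width is Almgren's filling argument \cite{Almgren62}. Generic
piecewise linear maps are a familiar source of families of cycles; see Gromov
\cite{Gromov}. The new point is the passage from a fixed surface to all the fibers
of $f$.

Section~\ref{sec:prelim} contains the preliminaries. Section~\ref{sec:sweepouts}
defines the sweepouts and shows that the width is positive.
Section~\ref{sec:flow} treats the heat flow on a fixed surface. Theorems~A and~B
are proved in Section~\ref{sec:existence}, and Theorem~C in
Section~\ref{sec:perelman}.

\section{Preliminaries}\label{sec:prelim}

In this section we recall the facts on harmonic maps and on surfaces of constant
curvature that are used later.

Embed $M$ isometrically in $\R^q$, with second fundamental form $\II$ and nearest
point projection $\pr$. Throughout, $\Sigma$ is a closed oriented surface, not
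necessarily connected. Its \emph{genus} is the sum of the genera of its
components. For a map $u\colon\Sigma\to M$ and a metric $h$ on $\Sigma$,
\[
 \Area(u)=\int_\Sigma|u_x\wedge u_y|\,dx\,dy\ \le\
 E(u,h)=\frac12\int_\Sigma|du|_h^2\,dA_h .
\]
The inequality holds between the integrands, with equality exactly where $u$ is
weakly conformal. The energy depends only on the conformal class of $h$.

We use three results of \cite{SU81}. A harmonic map of finite energy from a
punctured disk extends smoothly over the puncture. A harmonic map from $S^2$ is
weakly conformal. Its energy is bounded below by a positive constant, unless it is
constant. In particular, a nonconstant harmonic map of finite energy from $\R^2$
or from $\R\times S^1$ gives a minimal sphere, whose area is this energy.

It follows that the infimum $\Sph(M)$ is positive, and attained if it is finite.
Indeed, if a minimizing sequence has bounded gradients, a subsequence converges
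smoothly. Otherwise, rescaling at a maximum of the gradient gives a nonconstant
harmonic map from $\R^2$ of energy at most $\Sph(M)$.

The \emph{heat flow} for $h$ is the equation
$\partial_tu=\Delta_hu-\operatorname{tr}_h\II(du,du)$. We write $u(t)=u(\cdot,t)$.
Smooth solutions satisfy
\begin{equation}\label{eq:energy}
 E(u(T),h)+\int_0^T\!\!\int_\Sigma|\partial_tu|^2\,dA_h\,dt=E(u(0),h).
\end{equation}
By Struwe \cite{Struwe}, a solution with smooth initial value can become singular
in finite time only by splitting off a nonconstant harmonic sphere of energy at
most $E(u(0),h)$. So \emph{the flow is smooth for all time if
$E(u(0),h)<\Sph(M)$}. By parabolic theory it then depends continuously on
$(u(0),h)$ in $C^\infty(\Sigma\times[0,T])$, for every $T$.

A metric on $\Sigma$ is \emph{normalized} if each component has constant curvature
$1$, $0$ or $-1$, and each flat component has area one. Every metric is conformal
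to a normalized one, which can be chosen continuously in the $C^\infty$ topology
\cite{EE}. On a sphere this uses a three-point normalization.

The next lemma makes the energy of a family close to its area; compare
\cite{CM08,Zhou17}.

\begin{lemma}\label{lem:conformal}
Let $Z$ be compact, $z\mapsto u_z$ a continuous map from $Z$ to
$C^\infty(\Sigma,M)$, and $\eta>0$. There is a continuous family of normalized
metrics $h_z$ with $E(u_z,h_z)\le\Area(u_z)+\eta$.
\end{lemma}
\begin{proof}
Fix a metric $h_0$ and let $\tilde h_z=u_z^*g+\eps h_0$. Then
$|du_z|^2_{\tilde h_z}\le2$, so $E(u_z,\tilde h_z)$ is at most the area of
$\tilde h_z$. This tends to $\Area(u_z)$ as $\eps\to0$, uniformly in $z$. Take
for $h_z$ the normalized metric conformal to $\tilde h_z$.
\end{proof}

For a normalized metric put $\rho(x)=\min\{\inj(x),\frac12\}$. This function is
$1$-Lipschitz: it is constant on spheres and tori, and on a hyperbolic component
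$2\inj$ is the least displacement by a nontrivial deck transformation. We need
two standard facts on the thin and thick parts of $\Sigma$. For hyperbolic
components they are the collar theorem \cite[Section~4.1]{Buser} and the
Deligne--Mumford compactness theorem \cite[Chapter~IV]{Hummel}. For spheres and
flat tori they are elementary; a thin torus is cut along a shortest closed
geodesic.

\begin{enumerate}[label=\textup{(T\arabic*)}]
\item For small $r$, the set $\{\rho\le r\}$ is a union of cylinders
$[s_1,s_2]\times S^1$, whose number is bounded in terms of the genus. On each of
them
\[
 h=\varrho(s)^2(ds^2+d\theta^2),\qquad c^{-1}\rho\le\varrho\le c\rho ,
\]
and $c$ and the derivatives of $\log\varrho$ have universal bounds. A point $x$
with $\rho(x)$ small lies on the middle circle of an embedded cylinder
$(-T,T)\times S^1$ of this form, where $T\to\infty$ as $\rho(x)\to0$.
\item Every sequence $h_j$ of normalized metrics on $\Sigma$ has a subsequence
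with the following property. There are a closed Riemann surface $\bar S$, possibly
disconnected or empty, of genus at most that of $\Sigma$, the complement $S$ of a
finite subset of $\bar S$, and embeddings $\psi_j\colon S\to\Sigma$. The metrics
$\psi_j^*h_j$ converge smoothly on compact sets to a conformal metric on $S$. The
functions $\rho_j\circ\psi_j$ have a positive lower bound on each compact set. For
every $r>0$ there is a compact $K\subset S$ with
$\{\rho_j\ge r\}\subset\psi_j(K)$ for large $j$.
\end{enumerate}

\section{Sweepouts by the fibers of a generic map}\label{sec:sweepouts}

In this section we describe the fibers of a generic map, define the sweepouts,
and prove that the width is positive. Fix a pseudomanifold $X$ of dimension
$d\ge2$, put $m=d-2$, and fix a generic map $f\colon X\to\R^m$. Then $f$ is
injective on each simplex of dimension at most $m$, and has rank $m$ on each
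simplex of dimension at least $m$.

The first lemma shows that the fibers are surfaces with isolated singular points.

\begin{lemma}\label{lem:fibers}
Let $Y=f^{-1}(y)$, and let $P$ be the intersection of $Y$ with the $m$-skeleton of
$X$. Then $P$ is finite and $Y\setminus P$ is an oriented surface. Adding a point
at each end of $Y\setminus P$ gives a closed oriented surface $\Sigma(Y)$,
possibly empty. Its genus is at most $(d+1)N/4$, where $N$ is the number of
$d$-simplices of $X$.
\end{lemma}
\begin{proof}
Each simplex of dimension at most $m$ contains at most one point of $Y$. A point
$x\in Y\setminus P$ is interior to a simplex of dimension $d$ or $d-1$. In the
first case $Y$ is a plane near $x$. In the second case $f$ has rank $m$ on this
simplex, so $Y$ is near $x$ the union of two half-planes along a line, one in each
adjacent $d$-simplex. The orientations of $X$ and $\R^m$ orient the half-planes
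compatibly.

The intersections of $Y$ with the simplices of $X$ form a decomposition into
convex cells, with the points of $P$ among the vertices. So every edge lies in
exactly two $2$-cells, and $\Sigma(Y)$ is obtained by gluing the $2$-cells along
their edges. There are at most $N$ of them, each with at most $d+1$ sides. Hence
$\Sigma(Y)$ has at most $(d+1)N/2$ edges, and this number bounds its first Betti
number.
\end{proof}

The \emph{genus} of $Y$ is that of $\Sigma(Y)$, and $\gamma(f)$ is its maximum
over $y$.

We next describe how the fibers fit together. Choose a subdivision $X'$ of $X$ and
a triangulation $B$ of $f(X)$ for which $f\colon X'\to B$ is simplicial
\cite[Chapter~2]{RS}. Let $\tau$ be a simplex of $B$. For a simplex $\sigma$ of
$X'$ with $f(\sigma)=\tau$ and a vertex $v$ of $\tau$, let $\sigma_v$ be the face
of $\sigma$ lying over $v$. With $v$ ranging over the vertices of $\tau$, put
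\[
 Y_\tau=\bigcup_{f(\sigma)=\tau}\ \prod_v\sigma_v\ \subset\ \prod_vf^{-1}(v),
 \qquad
 \Theta_\tau\colon Y_\tau\times\tau\to X,\quad
 \Theta_\tau(x,t)=\sum_vt_vx_v ,
\]
where the $t_v$ are the barycentric coordinates of $t$. The products
$\prod_v\sigma_v$ are the \emph{cells} of $Y_\tau$.

For $t$ interior to $\tau$, the map $\Theta_\tau(\cdot,t)$ is a homeomorphism of
$Y_\tau$ onto $f^{-1}(t)$, affine on each cell. So the cells are points, segments,
triangles and squares. The points of $P$ correspond to vertices. By
Lemma~\ref{lem:fibers}, every edge lies in exactly two $2$-cells, and gluing the
$2$-cells along their edges gives the surface $\Sigma_\tau=\Sigma(f^{-1}(t))$. The
complex $Y_\tau$ is obtained from $\Sigma_\tau$ by identifying some vertices and
adding some isolated points.

For a face $\tau'$ of $\tau$, let $p_{\tau\tau'}\colon Y_\tau\to Y_{\tau'}$ forget
the coordinates $x_v$ with $v\notin\tau'$. It maps each cell affinely onto a
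cell, and
\begin{equation}\label{eq:faces}
 p_{\tau'\tau''}\circ p_{\tau\tau'}=p_{\tau\tau''},\qquad
 \Theta_\tau(x,t)=\Theta_{\tau'}(p_{\tau\tau'}x,t)\quad(t\in\tau').
\end{equation}

Let $\F(Y_\tau)$ be the space of continuous maps $Y_\tau\to M$ that are smooth on
each closed cell, with the topology of smooth convergence on each cell. The area
of such a map is the sum of the areas on the $2$-cells, and it is continuous on
$\F(Y_\tau)$. Let $\F_a(Y_\tau)$ be the open subset of maps of area less than $a$.

The next lemma compares the areas over a simplex and over its faces.

\begin{lemma}\label{lem:pullback}
The map $u\mapsto u\circ p_{\tau\tau'}$ is continuous from $\F(Y_{\tau'})$ to
$\F(Y_\tau)$ and does not increase area.
\end{lemma}
\begin{proof}
Continuity is clear. A $2$-cell of $Y_\tau$ is mapped either onto a cell of lower
dimension, and then it contributes no area, or isomorphically onto a $2$-cell
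$C'$. We show that at most one $2$-cell is mapped onto a given $C'$.

Let $t'$ be interior to $\tau'$. The polygon $\Theta_{\tau'}(C',t')$ meets the
interior of a $d$-simplex $\Delta$ of $X$, since a fiber meets the
$(d-1)$-skeleton in a set of dimension at most one. If $C$ is mapped onto $C'$,
then the simplex of $X'$ defining $C$ contains the one defining $C'$, so it lies
in $\Delta$. For $t$ interior to $\tau$, the convex polygon $\Theta_\tau(C,t)$
therefore lies in the plane cut out of the affine hull of $\Delta$ by $f=t$. It
converges to $\Theta_{\tau'}(C',t')$ as $t\to t'$. Two such polygons have a common
interior point for $t$ close to $t'$, so they come from the same cell.
\end{proof}

A \emph{sweepout} is a continuous map $\phi\colon X\to M$ such that
\[
 \phi_\tau(t)=\phi\circ\Theta_\tau(\cdot,t)
\]
defines a continuous map $\phi_\tau\colon\tau\to\F(Y_\tau)$ for every simplex
$\tau$ of $B$. By \eqref{eq:faces},
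\begin{equation}\label{eq:compat}
 \phi_\tau(t)=\phi_{\tau'}(t)\circ p_{\tau\tau'}\qquad(t\in\tau'\subset\tau).
\end{equation}
Conversely, continuous maps $\phi_\tau$ satisfying \eqref{eq:compat} define a
sweepout. Indeed, each point of $X$ has a unique representation
$\Theta_\tau(x,t)$ with $t$ interior to $\tau$, and the $\Theta_\tau$ form a
quotient map from $\bigsqcup_\tau Y_\tau\times\tau$ onto $X$. The same applies to
homotopies. Put
\[
 |\phi|=\sup_y\Area\bigl(\phi|_{f^{-1}(y)}\bigr)
 =\max_\tau\max_{t\in\tau}\Area(\phi_\tau(t)).
\]
The width $W(\phi_0,f)$ is the infimum of $|\phi|$ over the sweepouts that are
homotopic to $\phi_0$ as continuous maps. It is finite, because $\phi_0$ is
homotopic to a map that is smooth on each simplex of $X$.

The next proposition shows that the width of a nontrivial cycle is positive.

\begin{proposition}\label{prop:positive}
There is $\eps>0$ such that every sweepout $\phi$ with $|\phi|<\eps$ has
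$\phi_*[X]=0$ in $H_d(M;\Z)$.
\end{proposition}
\begin{proof}
We use two results of Federer and Fleming \cite{FF}, \cite[Section~4.4]{Federer}.
The integral currents in $M$ compute its singular homology. There is $\nu>0$ such
that every integral cycle of positive dimension and of mass $\mathbf M\le\nu$
bounds an integral current in $M$ of mass at most $\mathbf M$.

Let $Z_\tau$ be the group of cellular $2$-cycles of $Y_\tau$, and fix a basis of
each $Z_\tau$. Let $K\ge1$ bound the coefficients of the basis elements, and the
sum of the absolute values of the entries in each column of the matrices of
$(p_{\tau\tau'})_\#\colon Z_\tau\to Z_{\tau'}$.

Let $|\phi|<\eps$, and let $B'$ be a fine subdivision of $B$. For a simplex $\mu$
of $B'$ let $\tau(\mu)$ be the smallest simplex of $B$ containing it. For
$\mu\subset\tau$, with vertices $w$ and barycentric coordinates $t_w$, put
\[
 \phi'_\tau\Bigl(\sum_wt_ww\Bigr)=\pr\Bigl(\sum_wt_w\,\phi_\tau(w)\Bigr).
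\]
These maps satisfy \eqref{eq:compat}. If $B'$ is fine enough, they define a
sweepout $\phi'$ homotopic to $\phi$. It is smooth on each product $\mu\times C$,
where $C$ is a cell of $Y_{\tau(\mu)}$.

Orient the simplices of $B'$, and consider the chain complex
\[
 D_j=\bigoplus_{\dim\mu=j}\mu\times Z_{\tau(\mu)},\qquad
 \partial(\mu\times z)=\sum_{\mu'}\pm\,\mu'\times(p_{\tau(\mu)\tau(\mu')})_\#z ,
\]
where $\mu'$ ranges over the facets of $\mu$ with the usual signs. Let
$T(\mu\times z)$ be the push-forward of $\mu\times z$ under $\phi'$, an integral
current of dimension $j+2$. By \eqref{eq:compat}, $\partial T=T\partial$.

For a basis element $e$ of $D_0$, the mass of $T(e)$ is at most $K\eps$. For
$j\ge1$ the masses tend to zero uniformly with the mesh of $B'$, since the
derivatives of $\phi'$ along the cells stay bounded and those in the variables
$t_w$ tend to zero. So we may assume that $\mathbf M(T(e))\le K\eps$ for all basis
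elements. By induction on $j$ we choose integral currents $Q(e)$, extended
linearly, with
\[
 \partial Q(e)=T(e)-Q(\partial e),\qquad\mathbf M(Q(e))\le m_j ,
\]
where $m_0=K\eps$ and $m_j=K\eps+(j+1)Km_{j-1}$. The right side of the first
equation is a cycle of mass at most $m_j$. So the choice is possible if $\eps$ is
so small that all $m_j$ with $j\le m$ are at most $\nu$. This condition does not
involve $\phi$ or $B'$.

The images of the products $\mu\times C$ are the cells of a CW structure on $X$.
Its $d$-cells have $\dim\mu=m$ and $\dim C=2$. So the fundamental cycle has the
form $\zeta=\sum_{\dim\mu=m}\mu\times z_\mu$ with $2$-chains $z_\mu$. The part of
$\partial\zeta$ over the interior of $\mu$ is $\pm\mu\times\partial z_\mu$, so
each $z_\mu$ is a cycle. Thus $\zeta$ is a cycle in $D_m$, and
$T(\zeta)=\partial Q(\zeta)$. Since $T(\zeta)$ represents $\phi'_*[X]$, this class
is zero.
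\end{proof}

\section{The heat flow on a fixed surface}\label{sec:flow}

In this section we show that the heat flow lowers the area past every level that
is not a sum of areas of branched minimal surfaces, provided that this level is
less than $\Sph(M)$. The estimates are uniform in the normalized metric on the
domain.

The first lemma treats flows that lose almost no energy. Part (c) says that the
thin part of the domain carries almost no area.

\begin{lemma}\label{lem:slow}
Let $h_j$ be normalized metrics on $\Sigma$, and $u_j$ smooth solutions of the
heat flow for $h_j$ on $[0,1]$ with
\[
 E_0=\sup_jE(u_j(0),h_j)<\Sph(M),\qquad
 \int_0^1\!\!\int_\Sigma|\partial_tu_j|^2\longrightarrow0 .
\]
Put $v_j=u_j(1)$ and $\xi_j=\partial_tu_j(1)$. Then
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\rho_j^i\,|\nabla^iv_j|\le C_i$ for every $i\ge1$, with $C_i$ independent
of $j$;
\item $\int_\Sigma\rho_j^2|\xi_j|^2\,dA_{h_j}\to0$;
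\item $\lim_{r\to0}\limsup_j\Area\bigl(v_j|_{\{\rho_j\le r\}}\bigr)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $(x_j,t_j)$ maximize $\min\{\rho_j(x),\sqrt t\}\,|du_j|(x,t)$ on
$\Sigma\times[0,1]$, and suppose that the maximum tends to infinity along a
subsequence. Put $R_j=\min\{\rho_j(x_j),\sqrt{t_j}\}$ and
$r_j=1/|du_j|(x_j,t_j)$, so that $R_j/r_j\to\infty$. Since $\rho_j$ is
$1$-Lipschitz,
\[
 |du_j|\le2/r_j\qquad\text{on }B_{R_j/2}(x_j)\times[t_j-R_j^2/4,\,t_j].
\]
Rescale lengths by $1/r_j$ and time by $1/r_j^2$. By interior parabolic estimates
a subsequence converges smoothly to a solution on $\R^2\times(-\infty,0]$ with
$|du|(0,0)=1$ and energy at most $E_0$. The space-time integral of
$|\partial_tu|^2$ is invariant under this scaling, so the limit does not depend on
$t$. It gives a minimal sphere of area at most $E_0$, which is impossible. Hence
$\rho_j|du_j|\le C$ for $t\in[\frac14,1]$, and the interior estimates give (a).

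(b) By the Bochner formula, $w=|\partial_tu_j|^2$ satisfies
\[
 (\partial_t-\Delta)w\le C|du_j|^2w\le C\rho_j^{-2}w\qquad(\tfrac14\le t\le1).
\]
The parabolic mean value inequality on
$B_{\rho_j(x)/2}(x)\times[1-\rho_j(x)^2/4,1]$ gives
\[
 \rho_j(x)^2\,w(x,1)\le\frac C{\rho_j(x)^2}\int_0^1\!\!\int_{B_{\rho_j(x)/2}(x)}w .
\]
If $y\in B_{\rho_j(x)/2}(x)$, then $\frac23\rho_j(y)\le\rho_j(x)\le2\rho_j(y)$, so
these $x$ fill a set of area at most $C\rho_j(y)^2$. Integrating in $x$ and using
Fubini's theorem bounds the integral in (b) by $C\int_0^1\!\int_\Sigma w$.

(c) We first show that
\[
 \eta(r)=\limsup_j\ \sup_{\{\rho_j\le r\}}\rho_j|dv_j|
\]
tends to zero with $r$. Otherwise, along a subsequence, there are points $x_j$
with $\rho_j(x_j)\to0$ at which $\rho_j|dv_j|$ has a positive lower bound.
Restrict $v_j$ to the long cylinders about $x_j$ given by (T1). In the coordinates
$(s,\theta)$, with flat Laplacian $\Delta_0$,
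\begin{equation}\label{eq:cyl}
 \Delta_0v_j=\varrho^2\xi_j+\II(\partial_sv_j,\partial_sv_j)
 +\II(\partial_\theta v_j,\partial_\theta v_j),
\end{equation}
and by (b),
\begin{equation}\label{eq:tension}
 \int|\varrho^2\xi_j|^2\,ds\,d\theta=\int\varrho^2|\xi_j|^2\,dA_{h_j}
 \longrightarrow0 .
\end{equation}
By (a), a subsequence converges smoothly on compact sets to a nonconstant harmonic
map from $\R\times S^1$ of energy at most $E_0$. This again contradicts
$E_0<\Sph(M)$.

Now let $\eta(r)<\eta<1$, and let $Q=[s_1,s_2]\times S^1$ be one of the cylinders
forming $\{\rho_j\le r\}$, with $j$ large. Write $v=v_j$, and let $\bar v(s)$ be
the mean of $v$ in $\R^q$ over $\{s\}\times S^1$. In the flat metric of $Q$ we
have $|\nabla v|\le C\eta$, hence $|v-\bar v|\le C\eta$. Wirtinger's inequality
gives $\|v-\bar v\|_{L^2(Q)}\le\|\partial_\theta v\|_{L^2(Q)}\le(2E_0)^{1/2}$.
Integrate by parts and use \eqref{eq:cyl} and \eqref{eq:tension}:
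\begin{align*}
 \int_Q|\partial_\theta v|^2&\le\int_Q|\nabla(v-\bar v)|^2
 =\int_Q\langle\nabla v,\nabla(v-\bar v)\rangle\\
 &\le\int_Q|v-\bar v|\,|\Delta_0v|+\int_{\partial Q}|v-\bar v|\,|\partial_sv|
 \le o(1)+C\eta E_0+C\eta^2 .
\end{align*}
So $\Area(v|_Q)\le\|\partial_sv\|_{L^2(Q)}\|\partial_\theta v\|_{L^2(Q)}\le
C\sqrt\eta+o(1)$, with $C$ independent of $r$ and $j$. The number of cylinders is
bounded, and (c) follows.
\end{proof}

A number $W>0$ is \emph{regular for genus $\gamma$} if $W<\Sph(M)$ and there is no
finite collection of branched minimal surfaces with total area $W$ and total genus
at most $\gamma$. The next proposition is the deformation result on a fixed
surface.

\begin{proposition}\label{prop:gap}
Let $W$ be regular for genus $\gamma$, and let $\Sigma$ have genus at most
$\gamma$. For all sufficiently small $\delta>0$ the following holds. If $h$ is a
normalized metric on $\Sigma$ and $u(0)$ is a smooth map with
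$E(u(0),h)\le W+\delta$, then the heat flow is smooth on $[0,1]$ and
\[
 \Area(u(1))<W-\delta .
\]
\end{proposition}
\begin{proof}
The flow is smooth if $W+\delta<\Sph(M)$. If the conclusion fails, there are
$\delta_j\to0$, normalized metrics $h_j$ and flows $u_j$ such that $v_j=u_j(1)$
satisfies
\[
 W-\delta_j\le\Area(v_j)\le E(v_j,h_j)\le E(u_j(0),h_j)\le W+\delta_j .
\]
By \eqref{eq:energy}, Lemma~\ref{lem:slow} applies for large $j$. Pass to a
subsequence as in (T2). By Lemma~\ref{lem:slow}(a) we may assume that
$v_j\circ\psi_j$ converges smoothly on compact sets to a map $v\colon S\to M$. It
is harmonic by Lemma~\ref{lem:slow}(b). It is weakly conformal, because
$E(v_j,h_j)-\Area(v_j)\to0$ and this difference is the integral of a nonnegative
function.

For a compact $K\subset S$ we have $\Area(v|_K)\le W$. If
$\psi_j(K)\supset\{\rho_j\ge r\}$ for large $j$, then
\[
 \Area(v|_K)\ge W-\limsup_j\Area\bigl(v_j|_{\{\rho_j\le r\}}\bigr).
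\]
So $\Area(v)=W$ by Lemma~\ref{lem:slow}(c). In particular $v$ has finite energy
and extends smoothly to $\bar S$. The components of $\bar S$ on which $v$ is not
constant give branched minimal surfaces of total area $W$ and total genus at most
$\gamma$. This contradicts the regularity of $W$.
\end{proof}

\section{The existence theorem}\label{sec:existence}

In this section we prove Theorems~A and~B. We keep the notation of
Section~\ref{sec:sweepouts}.

The next lemma carries Proposition~\ref{prop:gap} over to the singular surfaces
$Y_\tau$, for families whose boundary values are already below the level.

\begin{lemma}\label{lem:compress}
Let $W$ be regular for genus $\gamma(f)$. For all sufficiently small $\delta>0$
and every simplex $\tau$ of $B$, each continuous map
\[
 u\colon(\tau,\partial\tau)\to\bigl(\F_{W+\delta}(Y_\tau),\F_{W-\delta}(Y_\tau)\bigr)
\]
is homotopic in $\F_{W+\delta}(Y_\tau)$, relative to $\partial\tau$, to a map into
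$\F_{W-\delta}(Y_\tau)$.
\end{lemma}
\begin{proof}
Let $\delta<W$ be so small that Proposition~\ref{prop:gap} holds for the finitely
many surfaces $\Sigma_\tau$. Write $Y=Y_\tau$ and $\Sigma=\Sigma_\tau$, and denote
the given maps by $u_z$, $z\in\tau$. If $\Sigma$ is empty, all areas vanish and
there is nothing to prove. Otherwise choose $\eta>0$ with
\[
 \Area(u_z)+2\eta<W+\delta\quad(z\in\tau),\qquad
 \Area(u_z)+2\eta<W-\delta\quad(z\in\partial\tau).
\]
We construct a homotopy along which the area at $z$ is at most
$\Area(u_z)+2\eta$, and which ends in $\F_{W-\delta}(Y)$. It is then a homotopy of
pairs. Since $\tau$ is a disk, it can be replaced by a homotopy relative to
$\partial\tau$ \cite[Section~4.1]{Hatcher}.

Identify each $2$-cell affinely with an equilateral triangle or a square of side
one. Then $\Sigma$ is a flat surface with cone points at the vertices. Let $r$ be
the distance from the set of vertices. The set $\{r<\frac12\}$ is a disjoint union
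of cones. Give $\Sigma$ the smooth structure defined by the flat charts away from
the vertices, and by the chart $re^{2\pi i\theta/\omega}$ at a vertex of cone
angle $\omega$. The \emph{radial map} of a function $\beta$ replaces $r$ by
$\beta(r)$ in each cone, and is the identity elsewhere. The isolated points of $Y$
play no role, and we keep the values there fixed.

\emph{Step 1.} We make the maps constant near the vertices. Let $\beta$ be smooth
and nondecreasing, with $\beta=0$ on $[0,\frac14]$ and $\beta(r)=r$ for
$r\ge\frac13$. Compose $u_z$ with the radial maps of $(1-s)r+s\beta(r)$,
$0\le s\le1$. They are smooth on each cell, and for $s<1$ they are diffeomorphisms
of each cell. So this is a homotopy in $\F(Y)$ along which the area is constant.
We may thus assume that $u_z$ is constant on each component of $\{r\le\frac14\}$.

\emph{Step 2.} We smooth the maps across the edges. Regard the $u_z$ as maps on
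$\Sigma$. They form a compact subset of $C^0\cap W^{1,2}$. Away from the vertices,
convolve $u_z$ in the flat metric with a radial mollifier of small width, and
project to $M$. This gives a continuous family $v_z\in C^\infty(\Sigma,M)$ with
$v_z=u_z$ on $\{r\le\frac15\}$. As the width tends to zero, $v_z\to u_z$ in
$C^0\cap W^{1,2}$, uniformly in $z$. So for small width the maps
$\pr((1-s)u_z+sv_z)$, $0\le s\le1$, form a homotopy in $\F(Y)$ with areas at most
$\Area(u_z)+\eta$.

\emph{Step 3.} We apply the heat flow on $\Sigma$. By Lemma~\ref{lem:conformal}
there is a continuous family of normalized metrics $h_z$ with
$E(v_z,h_z)\le\Area(u_z)+2\eta$. Let $v_z(x,s)$, $0\le s\le1$, be the heat flow of
$v_z$ for $h_z$. By \eqref{eq:energy} and Proposition~\ref{prop:gap},
\begin{equation}\label{eq:lower}
 \Area(v_z(\cdot,s))\le\Area(u_z)+2\eta,\qquad\Area(v_z(\cdot,1))<W-\delta .
\end{equation}

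\emph{Step 4.} We restore the identifications of the vertices. Let $\lambda$ be
the radial map of a smooth function that vanishes on $[0,\frac1{10}]$, has positive
derivative for $r>\frac1{10}$, and equals $r$ for $r\ge\frac15$. Let
$\chi\colon[0,\infty)\to[0,1]$ be smooth, with $\chi=0$ on $[0,\frac1{30}]$ and
$\chi=1$ on $[\frac1{15},\infty)$. Put
\[
 u_z^s(x)=v_z\bigl(\lambda(x),\,s\chi(r(x))\bigr)\qquad(x\in\Sigma,\ 0\le s\le1).
\]
Near a vertex $p$ this map has the constant value $v_z(p,0)=u_z(p)$. So it
descends to $Y$. It belongs to $\F(Y)$ and depends continuously on $(z,s)$, since
$v_z$ depends continuously on $z$ in $C^\infty(\Sigma\times[0,1])$. Moreover
$u_z^0=v_z$, because $v_z$ is constant on each component of $\{r\le\frac15\}$.

On each component of $\{r\le\frac1{10}\}$ the map $u_z^s$ depends only on $r$, so
it has no area there. On $\{r>\frac1{10}\}$ it equals $v_z(\cdot,s)\circ\lambda$,
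and $\lambda$ maps this set diffeomorphically onto the complement of the vertices.
Hence $\Area(u_z^s)=\Area(v_z(\cdot,s))$. By \eqref{eq:lower}, the homotopies of
Steps~1, 2 and~4 together have the required properties.
\end{proof}

\begin{remark}
Step~4 is the reason for taking $f$ generic. Sheets that meet at isolated points
can be rejoined at no cost in area. This would fail for sheets that meet along a
curve.
\end{remark}

We now combine these deformations over all simplices of $B$.

\begin{proof}[Proof of Theorem~B]
The width $W$ is finite, and it is positive by Proposition~\ref{prop:positive}.
Suppose that (a) and (b) both fail. Since $\Sph(M)$ is attained when it is finite,
$W<\Sph(M)$. So $W$ is regular for genus $\gamma(f)$. Take $\delta$ as in
Lemma~\ref{lem:compress}. We show by induction on $j=-1,0,\dots,m$ that there is a
sweepout $\phi$ homotopic to $\phi_0$ with
\begin{equation}\label{eq:induction}
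 |\phi|<W+\delta,\qquad
 \phi_\tau(\tau)\subset\F_{W-\delta}(Y_\tau)\quad\text{whenever }\dim\tau\le j .
\end{equation}
For $j=-1$ this holds by the definition of $W$.

Let $\phi$ satisfy \eqref{eq:induction} for $j-1$. We define homotopies
$\phi^s_\tau\colon\tau\to\F_{W+\delta}(Y_\tau)$, $0\le s\le1$, starting at
$\phi_\tau$ and satisfying \eqref{eq:compat} for each $s$.

If $\dim\tau<j$, let $\phi_\tau^s=\phi_\tau$. If $\dim\tau=j$, then $\phi_\tau$
maps $\partial\tau$ into $\F_{W-\delta}(Y_\tau)$, by \eqref{eq:compat} and
Lemma~\ref{lem:pullback}. Let $\phi^s_\tau$ be the homotopy of
Lemma~\ref{lem:compress}. It is constant on $\partial\tau$, so \eqref{eq:compat}
is preserved.

For $\dim\tau>j$ we proceed in order of increasing dimension. Suppose that the
homotopy is defined on all proper faces $\tau'$ of $\tau$. On $\tau'\times[0,1]$
put $\phi^s_\tau(t)=\phi^s_{\tau'}(t)\circ p_{\tau\tau'}$. By \eqref{eq:faces}
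these definitions agree on the intersections of the faces, and by
Lemma~\ref{lem:pullback} the values lie in $\F_{W+\delta}(Y_\tau)$. Together with
$\phi^0_\tau=\phi_\tau$ they give a continuous map
\[
 (\tau\times\{0\})\cup(\partial\tau\times[0,1])\to\F_{W+\delta}(Y_\tau).
\]
Extend it to $\tau\times[0,1]$ by composing with a retraction onto this subset.

The maps $\phi^s_\tau$ define a homotopy from $\phi$ to a sweepout that satisfies
\eqref{eq:induction} for $j$. For $j=m$ we obtain a sweepout homotopic to $\phi_0$
with $|\phi|<W-\delta$. This contradicts the definition of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $\hat M=M$ if $M$ is orientable, and let $\hat M$ be the orientable double
cover with the lifted metric otherwise. The given triangulation lifts to a
triangulation $\phi_0\colon X\to\hat M$ with at most $2N$ simplices of dimension
$n$. Then $X$ is a pseudomanifold and $\phi_{0*}[X]\ne0$. Choose the images of the
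vertices in general position in $\R^{n-2}$ to obtain a generic map $f$. By
Theorem~B and Lemma~\ref{lem:fibers}, $\hat M$ contains a branched minimal surface
of genus at most $\gamma(f)\le(n+1)N/2$. Its projection is a branched minimal
surface in $M$. Every closed manifold has a smooth triangulation
\cite{Whitehead}, so the first statement follows as well.
\end{proof}

\section{Perelman's width and minimal spheres}\label{sec:perelman}

In this section we prove Theorem~C. Again we work over one simplex at a time. We
fill the loops at the vertices by disks, and extend the choice of disks over the
higher skeleta. The obstructions are families of spheres.

The next lemma contracts such families.

\begin{lemma}\label{lem:spheres}
Let $0<b\le\Sph(M)$ be finite, $Z$ compact, and $z\mapsto u_z$ a continuous map
from $Z$ to $C^\infty(S^2,M)$ with $\Area(u_z)<b$. Then the $u_z$ can be deformed
to constant maps through maps of area less than $b$. The deformation is smooth on
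$S^2\times[0,1]$ and continuous in $z$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:conformal} there is a continuous family of round metrics $h_z$
with $\max_zE(u_z,h_z)<b$. The heat flows $u_z(t)$ exist for all time and have
area less than $b$.

Fix $z$. By \eqref{eq:energy}, Lemma~\ref{lem:slow} applies to the flows
$u_z(j+\cdot)$. So a subsequence of $u_z(j+1)$ converges smoothly to a harmonic
map of energy less than $\Sph(M)$, which is constant. Hence $E(u_z(t),h_z)\to0$ as
$t\to\infty$, uniformly in $z$ by Dini's theorem. Now apply
Lemma~\ref{lem:slow}(a) to $u_{z_j}(t_j+\cdot)$, for arbitrary $z_j$ and
$t_j\to\infty$. The second derivatives are bounded and the energies tend to zero,
so $\sup|du_z(t)|\to0$ uniformly in $z$.

For a large $t$ and a fixed $p\in S^2$, contract $u_z(t)$ linearly in normal
coordinates about its value at $p$. The areas along this contraction are at most
$C\sup|du_z(t)|^2<b$. Reparametrizing time joins the two deformations smoothly.
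\end{proof}

A \emph{path} of loops is a smooth map $[0,1]\times S^1\to M$ whose derivatives in
the first variable vanish to all orders at both ends. We write $PQ$ for the
concatenation of paths and $\bar P$ for the reverse path. Area is additive under
concatenation. Monotone reparametrizations do not change it, and we suppress the
homotopies between them. A \emph{cap} of a smooth loop $c$ is a path from some
constant loop to $c$. By mollification, $A(c)$ is the infimum of the areas of the
caps of $c$. Through the circles of latitude, the paths between constant loops
correspond to the smooth maps from $S^2$, up to reparametrization.

The next lemma is the extension step for caps of one loop.

\begin{lemma}\label{lem:caps}
Let $a+a'\le\Sph(M)$, and let $c$ be a smooth loop with a cap $D$ of area less
than $a$. Every continuous family of caps $P_z$ of $c$, $z\in\partial B^j$, of
area less than $a'$ extends over $B^j$ to a family of caps of area less than
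$a'+2a$.
\end{lemma}
\begin{proof}
Let $p$ be the constant loop at which $D$ starts. Running back along longer and
longer final parts of $D$ and returning deforms $P_z$ into $(P_z\bar D)D$, through
caps of area less than $a'+2a$.

The paths $P_z\bar D$ join constant loops to $p$ and have area less than $a+a'$.
Lemma~\ref{lem:spheres} deforms them, with the same bound on the area, into
constant paths. Their end points move during this deformation. We keep the end at
$p$ by appending the reversed trace of the end point, a path of constant loops,
which has no area. Followed by $D$, these paths are caps of $c$ of area less than
$a'+2a$.

We arrive at caps $Q_zD$, where $Q_z$ is a path of constant loops ending at $p$.
Shrinking $Q_z$ along itself to $p$ contracts the family to $D$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Suppose that $2kA(\alpha)<\Sph(M)$, and choose $a>A(\alpha)$ and $\eta>0$ with
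$2k(a+\eta)\le\Sph(M)$. Take $\Gamma\in\alpha$ with $A(\Gamma(x))<a$ for all $x$.
The filling area is continuous on $\Lambda M$ \cite[Section~2]{Qin}. So, after
making the loops constant on a collar of $\partial B^k$ and mollifying, we may
assume that $\Gamma$ is smooth in all variables. Identify $B^k$ with a cube, and
triangulate it so finely that $\Gamma$ maps every segment contained in a simplex
to a path of area less than $\eta$.

Put $a_j=a+2j(a+\eta)$. We choose caps $P(x)$ of $\Gamma(x)$, continuously in $x$,
of area less than $a_j$ on the $j$-skeleton. On $\partial B^k$ let $P(x)$ be the
constant path. At the remaining vertices take any caps of area less than $a$.

Let $\mu$ be a $j$-simplex not contained in $\partial B^k$, with $1\le j\le k$ and
barycenter $x_0$, and suppose that $P$ is defined on $\partial\mu$. Parametrize
$\mu$ by $x_0+t(x-x_0)$, with $x\in\partial\mu$ and $0\le t\le1$. For
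$t\ge\frac12$, append to $P(x)$ the image under $\Gamma$ of the segment from $x$
to $x_0+(2t-1)(x-x_0)$. At $t=\frac12$ this gives caps of $\Gamma(x_0)$ of area
less than $a_{j-1}+\eta$. Since
\[
 a+a_{j-1}+\eta\le2j(a+\eta)\le\Sph(M),
\]
Lemma~\ref{lem:caps} extends them over $\{t\le\frac12\}$, with area less than
$a_{j-1}+\eta+2a$. We now have, for each $y\in\mu$, a cap of $\Gamma(\vartheta(y))$,
where $\vartheta\colon\mu\to\mu$ is continuous and fixes $\partial\mu$. Appending
the image of the segment from $\vartheta(y)$ to $y$ extends $P$ over $\mu$, with
area less than $a_j$.

Thus $P$ is defined on all of $B^k$. Running along the caps backwards is a homotopy
of pairs from $\Gamma$ to a map into $M$. This contradicts the nontriviality of
$\alpha$. Hence $\Sph(M)\le2kA(\alpha)$, and $\Sph(M)$ is the area of a minimal
sphere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Almgren62} F. J. Almgren, Jr., \emph{The homotopy groups of the integral
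cycle groups}, Topology \textbf{1} (1962), 257--299.

\bibitem{Almgren65} F. J. Almgren, Jr., \emph{The theory of varifolds},
mimeographed notes, Princeton, 1965.

\bibitem{Buser} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces},
Birkh\"auser, 1992.

\bibitem{Chang} S. X. Chang, \emph{Two-dimensional area minimizing integral
currents are classical minimal surfaces}, J. Amer. Math. Soc. \textbf{1} (1988),
699--778.

\bibitem{ChengZhou} D. R. Cheng and X. Zhou, \emph{Existence of classical minimal
surfaces in $4$ and $5$-manifolds}, preprint.

\bibitem{CM08} T. H. Colding and W. P. Minicozzi II, \emph{Width and finite
extinction time of Ricci flow}, Geom. Topol. \textbf{12} (2008), 2537--2586.

\bibitem{DSS} C. De Lellis, E. Spadaro and L. Spolaor, \emph{Regularity theory for
$2$-dimensional almost minimal currents III: Blowup}, J. Differential Geom.
\textbf{116} (2020), 125--185.

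\bibitem{EE} C. J. Earle and J. Eells, \emph{A fibre bundle description of
Teichm\"uller theory}, J. Differential Geom. \textbf{3} (1969), 19--43.

\bibitem{Federer} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents},
Ann. of Math. (2) \textbf{72} (1960), 458--520.

\bibitem{Gromov} M. Gromov, \emph{Singularities, expanders and topology of maps.
Part 2}, Geom. Funct. Anal. \textbf{20} (2010), 416--526.

\bibitem{GOR} R. D. Gulliver, R. Osserman and H. L. Royden, \emph{A theory of
branched immersions of surfaces}, Amer. J. Math. \textbf{95} (1973), 750--812.

\bibitem{Hatcher} A. Hatcher, \emph{Algebraic topology}, Cambridge University
Press, 2002.

\bibitem{Hummel} C. Hummel, \emph{Gromov's compactness theorem for
pseudo-holomorphic curves}, Birkh\"auser, 1997.

\bibitem{LF} L. A. Lyusternik and A. I. Fet, \emph{Variational problems on closed
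manifolds}, Dokl. Akad. Nauk SSSR \textbf{81} (1951), 17--18.

\bibitem{Perelman} G. Perelman, \emph{Finite extinction time for the solutions to
the Ricci flow on certain three-manifolds}, arXiv:math/0307245.

\bibitem{PR} A. Pigati and T. Rivi\`ere, \emph{A proof of the multiplicity $1$
conjecture for min-max minimal surfaces in arbitrary codimension}, Duke Math. J.
\textbf{169} (2020), 2005--2044.

\bibitem{Pitts} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on
Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{Qin} Z. Qin, \emph{Sectional curvature and the rigidity of Perelman's
width}, arXiv:2611.36711.

\bibitem{Riviere} T. Rivi\`ere, \emph{A viscosity method in the min-max theory of
minimal surfaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017),
177--246.

\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to
piecewise-linear topology}, Springer, 1972.

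\bibitem{RTZ} M. Rupflin, P. M. Topping and M. Zhu, \emph{Asymptotics of the
Teichm\"uller harmonic map flow}, Adv. Math. \textbf{244} (2013), 874--893.

\bibitem{SU81} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal
immersions of $2$-spheres}, Ann. of Math. (2) \textbf{113} (1981), 1--24.

\bibitem{SU82} J. Sacks and K. Uhlenbeck, \emph{Minimal immersions of closed
Riemann surfaces}, Trans. Amer. Math. Soc. \textbf{271} (1982), 639--652.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Existence of incompressible minimal
surfaces and the topology of three dimensional manifolds with non-negative scalar
curvature}, Ann. of Math. (2) \textbf{110} (1979), 127--142.

\bibitem{Struwe} M. Struwe, \emph{On the evolution of harmonic mappings of
Riemannian surfaces}, Comment. Math. Helv. \textbf{60} (1985), 558--581.

\bibitem{Whitehead} J. H. C. Whitehead, \emph{On $C^1$-complexes}, Ann. of Math.
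(2) \textbf{41} (1940), 809--824.

\bibitem{Zhou10} X. Zhou, \emph{On the existence of min-max minimal torus}, J.
Geom. Anal. \textbf{20} (2010), 1026--1055.

\bibitem{Zhou17} X. Zhou, \emph{On the existence of min-max minimal surface of
genus $g\ge2$}, Commun. Contemp. Math. \textbf{19} (2017), 1750041.

\bibitem{Zhu} M. Zhu, \emph{Harmonic maps from degenerating Riemann surfaces},
Math. Z. \textbf{264} (2010), 63--85.

\end{thebibliography}
\end{document}
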